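\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bu}{{\mathbf u}}
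\newcommand{\tM}{\widetilde M}

\title{A converse to the Selberg trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed negatively curved manifold of dimension $2$ or $3$ has constant curvature if and only if its Laplace spectrum is the non-trivial divisor of a Dirichlet series. In every dimension, an exact trace formula forces constant scalar curvature, and Selberg's formula characterizes hyperbolic manifolds. We assume no pinching, no analyticity and nothing about multiplicities of lengths. The proof shows that the wave trace determines two Dirichlet integrals over the unit tangent bundle. For surfaces, one of them gives the Godbillon--Vey number of the weak unstable foliation.
\end{abstract}

\maketitle

\section{Introduction}

For a closed hyperbolic surface of genus $g$, with Laplace eigenvalues $\frac14+\tau_j^2$, the Selberg trace formula \cite{S} is the identity of distributions on $\RR_+^*$
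\begin{equation}\label{eqn:selberg}
2\sum_j\cos(\tau_jt)=-(g-1)\frac{\cosh(t/2)}{\sinh^2(t/2)}+\sum_\gamma\frac{\ell_\gamma/n_\gamma}{2\sinh(\ell_\gamma/2)}\,\delta_{\ell_\gamma}\,.
\end{equation}
Here $\gamma$ runs over the oriented closed geodesics, $\ell_\gamma$ is the length, and $\gamma$ covers a primitive geodesic $n_\gamma$ times. The right hand side is an atomic measure plus a smooth function. We call a formula of this shape \emph{exact}.

Mu\~noz and P\'erez Marco \cite{MPM} showed that every meromorphic Dirichlet series of finite order has a Poisson-Newton formula, and that (\ref{eqn:selberg}) is the one attached to the Selberg zeta function. They end by proposing to read the Gutzwiller trace formula in the same way, with the zeros of a dynamical zeta function related to quantum energy levels. This raises the converse question. For which manifolds are the numbers $\pm i\tau_j$, where $c+\tau_j^2$ are the Laplace eigenvalues, the non-trivial zeros of a Dirichlet series? More generally, which manifolds have an exact trace formula, for some value of the shift $c$?

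Our main result (theorem \ref{thm:main}) concerns an arbitrary closed smooth manifold of negative curvature and dimension $n$.

\medskip
\emph{If the trace formula is exact, then the scalar curvature $S$ is constant and
$$
c\leq-\frac{n-1}{4n}\,S\,.
$$
Equality holds exactly when the sectional curvature is constant. For $n=2$ and $n=3$, equality always holds.}
\medskip

This answers both questions in negative curvature for $n\leq3$. For every $n$, it shows that only hyperbolic manifolds satisfy Selberg's formula with its usual identity term, whatever masses are put on the geometric side. The other rank one locally symmetric spaces have exact formulas with strict inequality. We characterize them within their homotopy type (theorem \ref{thm:rank-one}), but we do not classify all cases of strict inequality for $n\geq4$.

In variable curvature, each closed geodesic contributes to the wave trace a Dirac mass followed by weaker singularities \cite{DG}. Their coefficients, the wave invariants, are given by a quantum Birkhoff normal form (see \cite{Gu}, \cite{Z}). The spectrum sees only their sums over all geodesics of the same length, and these sums can cancel. For this reason inverse results based on them usually assume a simple length spectrum. The heat invariants detect constant curvature for $n\leq5$ \cite{T}. In all dimensions, hyperbolic metrics are determined among nearby metrics by the Laplace spectrum \cite{Sh} and by the length spectrum (see \cite{DDMO}, \cite{Hu}).

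We avoid separating the geodesics. We put the $j$-th wave invariants of all of them into one Dirichlet series $D_j(s)$, continue it across the imaginary axis, and take its mean value on a vertical line. The result is the Liouville average of the $j$-th term in the WKB expansion of a wave carried by horospheres. For $j=3$ this average is
$$
\int_{SM}|\nabla\psi_1|^2\,d\mu\,,
$$
where $\psi_1$ is the first WKB correction. If the trace formula is exact, the integral is zero, and so horospherical waves propagate without distortion. The geometric conclusions follow from this.

The analysis builds on the work of Faure and Tsujii on the first band of Ruelle resonances (see \cite{FT1}, \cite{FT2}). The closest earlier use of that theory is by Humbert \cite{Hu}. From the concentration of the first band at a Liouville average, he proves that a strictly $\frac19$-pinched surface with the length spectrum of a hyperbolic metric is hyperbolic. We need a version for cocycles of infinite rank, without pinching, and we prove it in section \ref{sec:determinants}.

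\section{Horospherical waves}\label{sec:waves}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n=d+1\geq2$, with sectional curvature $\leq-\chi^2<0$. We write $\tM$ for its universal cover, $\varphi_t$ for the geodesic flow on $SM$, $X$ for its generator, $\mu$ for the Liouville probability measure, and $\Delta=\operatorname{div}\nabla$. We fix $c\in\RR$.

Take Fermi coordinates $(t',y)$ along the geodesic of $v\in SM$. A family of parallel hypersurfaces orthogonal to it has equations $t'=t-z(t,y)$, with $z=\frac12\la Uy,y\ra+O(|y|^3)$. The eikonal equation is an ordinary differential equation for the jet of $z$ of any given order, whose right hand side is polynomial in the jet and smooth in $v$. Its quadratic part is the Riccati equation for $U$. The normal flow moves $y$ with velocity $Y=Uy+O(|y|^2)$.

Both the linearized eikonal equation and the transport equation $\dot f=-Y\cdot\partial_yf$ are \emph{triangular}: they act on a homogeneous polynomial by $-(Uy)\cdot\partial_y$, plus terms of higher degree.

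\begin{lemma}\label{lem:jets}
Consider a triangular system with bounded coefficients and $U\geq\chi$. The block of its time $t$ map from degree $j$ to degree $j'$ vanishes for $j'<j$, and is $O(e^{-j\chi t})$ for $j'\geq j$.
\end{lemma}

\begin{proof}
On symmetric $j$-tensors, $-(Uy)\cdot\partial_y$ is symmetric and $\leq-j\chi$. Use Duhamel's formula and induction on $j'$.
\end{proof}

Spheres and unstable horospheres satisfy $U\geq\chi$. Let $e(v)$ be the jet of the unstable horosphere of $v$, and put $m=\tr U$ and $J_t=\int_0^tm\circ\varphi_u\,du$. Thus $e^{J_t}$ is the unstable Jacobian.

A weak unstable leaf of $S\tM$ is the graph of $\nabla b$ for a Busemann function $b$. We identify it with $\tM$, so that $X=\nabla b$ and $m=\Delta b$. Let $\cC$ be the space of functions, or leafwise tensors, on $SM$ whose leafwise derivatives of all orders are continuous on $SM$. It is classical that $e,m\in\cC$. Given $f\in\cC$, we solve $X\psi=f$ on each leaf by requiring
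$$
\psi(v)-\psi(v')=\int_{-\infty}^0\big(f(\varphi_tv)-f(\varphi_tv')\big)\,dt
$$
for $v,v'$ on the same horosphere. This fixes $\psi$ up to a constant on each leaf, and $d\psi\in\cC$ by lemma \ref{lem:jets}. All transport equations on leaves are solved in this way.

\begin{definition}
Let $Xw=-m/2$, $A=e^w$ and $\Delta_w=\Delta+2\nabla w\cdot\nabla$. The distortion is
$$
q=A^{-1}(\Delta+c)A=\Delta w+|\nabla w|^2+c\,.
$$
We define $\psi_1,\psi_2,\psi_3$ by
$$
X\psi_1=q,\qquad X\psi_2=\Delta_w\psi_1,\qquad X\psi_3=\Delta_w\psi_2+|\nabla\psi_1|^2,
$$
and we set $\Lambda_j=\int X\psi_j\,d\mu$.
\end{definition}

These are the WKB equations. Indeed, with $h=1/(2s)$, the function $Ae^{-sb+\psi}$ is annihilated by $s^2-\Delta-c$ if and only if
\begin{equation}\label{eqn:wkb}
X\psi=h\,(q+\Delta_w\psi+|\nabla\psi|^2)\,.
\end{equation}

\begin{lemma}\label{lem:Lambda}
We have $\Lambda_1=c-\int|\nabla w|^2\,d\mu$, $\Lambda_2=0$ and $\Lambda_3=\int|\nabla\psi_1|^2\,d\mu$.
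\end{lemma}

\begin{proof}
By Sinai's formula, the conditional measures of $\mu$ on weak unstable leaves are multiples of $A^2d\vol$. As $\Delta_w=A^{-2}\operatorname{div}A^2\nabla$, a partition of unity gives $\int\Delta_w\psi\,d\mu=0$ whenever $d\psi\in\cC$. It remains to note that $q=\Delta_ww-|\nabla w|^2+c$.
\end{proof}

\section{Wave invariants}\label{sec:invariants}

Let $c+\tau_j^2$ be the eigenvalues of $-\Delta$, repeated with multiplicity.

\begin{definition}
The manifold $M$ has an exact trace formula with shift $c$ if, on $\RR_+^*$, the distribution $\sum_j\cos(\tau_jt)$ is a locally finite combination of Dirac masses plus a smooth function.
\end{definition}

Suppose that a Dirichlet series, meromorphic of finite order, has divisor $\{\pm i\tau_j\}$ up to a divisor contained in a left cone. We then say that the spectrum is its \emph{non-trivial divisor}. In this case the trace formula is exact. Indeed, the sum $\sum n_\rho e^{\rho t}$ over the whole divisor is atomic \cite[Theorem 4.1]{MPM}, and the cone contributes an analytic function \cite[Lemma 6.1]{MPM}.

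Let $E(t,x,x')$ be the kernel of $\sin(t\sqrt{-\Delta-c})/\sqrt{-\Delta-c}$ on $\tM$. We identify closed geodesics with non-trivial conjugacy classes of deck transformations $\gamma=\gamma_0^{n_\gamma}$, with $\gamma_0$ primitive. On $\RR_+^*$, and modulo a smooth function, $\sum_j\sin(\tau_jt)/\tau_j$ is the sum of the distributions
$$
W_\gamma(t)=\int_{\la\gamma_0\ra\backslash\tM}E(t,\gamma x,x)\,dx\,.
$$
Each $W_\gamma$ vanishes for $t<\ell_\gamma$. It is smooth for $t>\ell_\gamma$, since the displacement function of $\gamma$ has no critical point off the axis.

Let $G_s$ and $I_\gamma(s)$ be the Laplace transforms of $E$ and $W_\gamma$, after multiplying by a cutoff equal to $1$ on a long interval $[0,R]$. Then $(s^2-\Delta-c)G_s=\delta+O(s^Ce^{-sR})$ as $s\to+\infty$. Let $r$ be the distance and $\Theta=r^d\theta$ the volume density in polar coordinates. For $0<r<R$, the Hadamard parametrix \cite{Be} gives an expansion
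\begin{equation}\label{eqn:hadamard}
G_s\sim\theta^{-1/2}\sum_{j\geq0}a_j(x,x')\int_0^\infty(4\pi u)^{-n/2}u^je^{-s^2u-r^2/4u}\,du\,,
\end{equation}
which can be differentiated. The $a_j$ are smooth and symmetric, with $a_0=1$ and $a_1(x,x)=S(x)/6+c$.

Fix $\gamma$, of length $\ell$, and let $b$ be the Busemann function of its repelling fixed point. Use coordinates $(t,y)$, where $t=b$ and $y$ labels the integral curves of $X$. Then $A^2d\vol=dt\,dy$ for a measure $dy$ independent of $t$, and
$$
A^{-1}(s^2-\Delta-c)A=s^2-\partial_t^2-D(t)\,,
$$
where $D(t)$ is a symmetric second order operator in $y$. Define $H=\sum_{j\geq1}h^jH_j$ by
$$
H=h\,(D+\dot H+H^2)\,.
$$
So $H_j$ is a differential operator in $y$ of order $\leq2j$. With $N=s-H$ we have
\begin{equation}\label{eqn:factor}
N^2-\dot N=s^2-D,\qquad s^2-\partial_t^2-D=(N-\partial_t)(\partial_t+N)\,.
\end{equation}
Let $V(t,t')$ be the formal propagator of $\partial_t+N$. The deck transformation is $(t,y)\mapsto(t+\ell,g(y))$, where $g$ is a contraction, and it multiplies $A$ by $e^{-J_\ell/2}$. The \emph{monodromy} is
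$$
\Pi(t)=e^{-J_\ell/2}g^*V(t+\ell,t)\,.
$$
Each coefficient of $e^{s\ell}\Pi$, as a series in $h$, has the form $f\mapsto\sum c_\alpha\cdot(\partial^\alpha f)\circ g$. Such an operator has a flat trace $\tr^\flat$, the integral of its kernel over the diagonal. The flat trace vanishes on commutators with differential operators. We put
$$
T_\gamma(h)=\sum_{j\geq0}T_{\gamma,j}h^j=e^{s\ell}\tr^\flat\Pi(0)\,.
$$
If $\cP_\gamma$ is the linearized Poincar\'e map, then $T_{\gamma,0}=|\det(1-\cP_\gamma)|^{-1/2}$. The use of such a local problem to compute wave invariants is familiar in physics (see \cite{VR}).

\begin{proposition}\label{prop:monodromy}
As $s\to+\infty$,
$$
I_\gamma(s)\sim-\frac1{2s\,n_\gamma}\,\frac{\partial}{\partial s}\Big(e^{-s\ell}\,T_\gamma\big(1/(2s)\big)\Big)\,.
$$
\end{proposition}

\begin{proof}
For $t>t'$, let $\cG(t,t')$ be the operator in $y$ with kernel $G_s(x,x')/(A(x)A(x'))$. The phase $r-(t-t')$ is non-negative. It vanishes only at $y=y'$, and there its Hessian is non-degenerate. By Laplace's method,
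$$
\cG(t,t')\sim e^{-s(t-t')}\sum_{j\geq1}h^jK_j(t,t')\,,
$$
where the $K_j$ are differential operators and $K_1$ is a positive function. On such series $N-\partial_t=2s+O(1)$ is injective. Hence $(\partial_t+N)\cG=0$ by (\ref{eqn:factor}), and $\cG=V(t,t')Q(t')$ for a formal series $Q$ with invertible leading coefficient.

For $t>u>t'$, Green's formula on $\{b>u\}$ gives
$$
\cG(t,t')=\partial_u\cG(t,u)\,\cG(u,t')-\cG(t,u)\,\partial_u\cG(u,t')\,,
$$
that is, $\dot Q+NQ+QN=1$. The graph of $g$ is transversal to the diagonal, so Laplace's method also gives
$$
I_\gamma(s)\sim\int_0^{\ell/n_\gamma}\tr^\flat(\Pi Q)\,dt\,.
$$
Write $N_s=\partial_sN$. We have $\dot N_s=NN_s+N_sN-2s$ and $\dot\Pi=\Pi N-N\Pi$. Therefore
$$
\frac d{dt}\tr^\flat(\Pi QN_s)=\tr^\flat(\Pi N_s)-2s\tr^\flat(\Pi Q)\,.
$$
All these traces have period $\ell/n_\gamma$. Integrate, and use Duhamel's formula $\partial_s\tr^\flat\Pi(0)=-\int_0^\ell\tr^\flat(\Pi N_s)\,dt$.
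\end{proof}

\begin{definition}
We set
$$
D_j(s)=\sum_\gamma\frac{T_{\gamma,j}}{n_\gamma}\,e^{-s\ell_\gamma},\qquad Z(s)=e^{-D_0(s)}\,.
$$
The function $Z$ is the Gutzwiller--Voros zeta function.
\end{definition}

\begin{corollary}\label{cor:Dj}
The spectrum and the shift $c$ determine every $D_j$. If the trace formula is exact, then $D_j=0$ for $j\geq1$.
\end{corollary}

\begin{proof}
Let $T=\sum_{\ell_\gamma=\ell}T_\gamma/n_\gamma$. Near $\ell$, the spectrum determines $\sum_{\ell_\gamma=\ell}W_\gamma$ up to a smooth function vanishing for $t<\ell$. Such a function does not change the expansion of the Laplace transform. So the formal series $\ell T-\partial_sT$ is determined, and hence so is $T$. In the exact case the singularity is a step function. Then $\ell T-\partial_sT$ is constant, and so is $T$.
\end{proof}

\section{Dynamical determinants}\label{sec:determinants}

\subsection{Cocycles}

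Fix a finite disjoint union $\Sigma\subset SM$ of open discs transversal to the flow, relatively compact in a larger such union. We choose it so that a compact set $\Sigma_0\subset\Sigma$ meets every orbit segment of some length $t_0$. The \emph{returns} are the pairs $(x,t)$ with $t>0$ and $x,\varphi_tx\in\Sigma$. Return times are bounded below. Locally $t=\tau(x)$, and we call $F(x)=\varphi_{\tau(x)}x$ a \emph{branch}. We project the stable and unstable bundles $E_s,E_u$ to $T\Sigma$, keeping the norms given by the horospheres.

A \emph{cocycle} is a smooth map $B$ from the returns to the trace class operators on a separable Hilbert space $\cF$, bounded for bounded $t$, with $B(x,t+t')=B(\varphi_tx,t')B(x,t)$. For large $\Re s$, its determinant is
$$
d_B(s)=\exp\Big(-\sum_\gamma\frac{e^{-s\ell_\gamma}\tr B_\gamma}{n_\gamma\,|\det(1-\cP_\gamma)|}\Big)\,,
$$
where $B_\gamma$ is the value of $B$ around $\gamma$.

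\begin{definition}
The cocycle is subcritical if $\|B(x,t)\|\leq Ce^{J_t/2-\chi t/4}$. It is critical with exponent $\phi\in C(SM,\RR)$, $|\phi|\leq\chi/16$, if it preserves a continuous field of lines $\cL$ such that
$$
\|B(x,t)|_\cL\|\asymp e^{J_t/2+\int_0^t\phi(\varphi_ux)du},\qquad\operatorname{dist}(B(x,t)\xi,\cL)\leq Ce^{J_t/2-\chi t/4}|\xi|\,.
$$
Its gap is the set of $z\in\CC$ with $\Re z>-\chi/4$ and, in the critical case, $\Re z\notin[\min\phi,\max\phi]$.
\end{definition}

In both cases $\|B(x,t)\|\leq Ce^{J_t/2+\chi t/16}$.

Choose $\vartheta\in C_c^\infty(\Sigma,[0,1])$ equal to $1$ on $\Sigma_0$. For functions $u$ with values in $\cF^*$, put $\cU_tu(x)=e^{-st}B(x,t)^\top u(\varphi_tx)$ and
$$
\tilde Lu(x)=\sum_t\ \prod_{t'<t}\big(1-\vartheta(\varphi_{t'}x)\big)\;\cU_t(\vartheta u)(x)\,,
$$
where $t,t'$ run over the return times of $x$. Only bounded times contribute. Induction on the number of returns gives
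\begin{equation}\label{eqn:renewal}
\tilde Lu=\cU_t\tilde Lu+\sum_{t'\leq t}\cU_{t'}\big(\vartheta\,(u-\tilde Lu)\big)\,.
\end{equation}
Let $L=\vartheta_1\tilde L$, with $\vartheta_1\in C_c^\infty(\Sigma)$ equal to $1$ near $\supp\vartheta$. Then
\begin{equation}\label{eqn:flat}
\log d_B(s)=-\sum_{p\geq1}\frac1p\tr^\flat L^p\,.
\end{equation}
To see this, mark each visit of $\gamma$ to $\Sigma$ independently with probability $\vartheta$. Some visit is surely marked. The closed paths along $\gamma$ in $\tr^\flat L^p$ correspond to markings with $p$ points, one of them distinguished, modulo the $n_\gamma$ rotations. The probabilities add up to $1$.

\subsection{Magnetic symbols}

From now on $s=z+ik$, with $z$ bounded and $k\geq1$. All estimates are uniform in $k$. By Darboux's theorem we regard $\Sigma$ as a bounded open set of $(\RR^{2d},\omega)$. Let $\alpha=\frac12\omega(x,dx)$. It differs from the restriction of the contact form by an exact form, which we remove by conjugating with a phase. Then $L$ is a finite sum of \emph{branch operators}
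$$
\cU u=a\,e^{-ik\tau}\,u\circ F,\qquad F^*\alpha-\alpha=d\tau\,,
$$
with compactly supported amplitudes $a$. A Fourier expansion writes each amplitude as a rapidly convergent sum of scalar amplitudes times fixed trace class operators. So it is enough to treat scalar amplitudes. We allow them to depend on $k$, with $|\partial^\beta a|\leq C_\beta k^{|\beta|/2}$.

Put $\hat\zeta=k^{-1/2}(-i\partial-k\alpha)$ and $\la\hat\zeta\ra^2=1+\sum\hat\zeta_j^2$. The components of $\hat\zeta$ satisfy the canonical commutation relations. Let $H^p_k=\la\hat\zeta\ra^{-p}L^2$, for $p\in\ZZ$. For a symbol $a(x,\zeta)$ in the usual class $S^l$, $l\in\ZZ$, with compact support in $x$, let $\Op(a)$ have kernel
$$
\frac{k^d}{(2\pi)^{2d}}\,e^{ik\alpha(x)\cdot(x-x')}\int e^{i\sqrt k(x-x')\cdot\zeta}a(x,\zeta)\,d\zeta\,.
$$
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert-Schmidt norms.

\begin{lemma}\label{lem:calculus}
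\emph{(a)} $\Op(a):H_k^{p+l}\to H_k^p$ and $\cU:H^p_k\to H^p_k$ are bounded. For $p>d$ and any function $\beta$, $\|\beta\la\hat\zeta\ra^{-p}\|_2=C_pk^{d/2}\|\beta\|_{L^2}$.

\emph{(b)} Let $a,a'$ be bounded in $S^0$ and supported in $\la\zeta\ra\asymp R$ and $\la\zeta\ra\asymp R'$. Put $R_*=R+R'$. Suppose that $|\zeta-dF(x')^\top\zeta'|\geq\epsilon R_*$ whenever $(x,\zeta)\in\supp a$, $(Fx',\zeta')\in\supp a'$ and $|x-x'|\leq\epsilon$. Then $\Op(a)\,\cU\Op(a')$ has norm $O(R_*^{-\infty})$ between any two spaces $H^p_k$, and trace norm $O(k^dR_*^{-\infty})$.

\emph{(c)} For symbols that are Schwartz in $\zeta$, products and adjoints are given by the Weyl calculus in $\zeta$ at each $x$. Conjugation by $u\mapsto e^{-ik\tau}u\circ F$ is given by the cotangent lift of $F$. The errors are $O(k^{-1/2})$ between any two spaces $H^p_k$.
\end{lemma}

\begin{proof}
Use the variable $\mathsf x=\sqrt k\,x$, and write $\mathsf F$ for the rescaled branch.

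(a) For $l=p=0$, the bound on $\Op(a)$ is the Calder\'on-Vaillancourt theorem. The general case follows because $\hat\zeta\Op(a)$ and $\Op(a)\hat\zeta$ have symbol $\zeta a$ modulo $S^l$. A branch operator transforms $\hat\zeta$ by $dF^\top$, up to bounded terms. The last formula follows from the spectral resolution of the Landau Hamiltonian $\la\hat\zeta\ra^2$.

(b) The kernel at $(\mathsf x,\mathsf x'')$ is an integral over $\mathsf x',\zeta,\zeta'$. Its phase is
$$
(\mathsf x-\mathsf x')\cdot\zeta+(\mathsf F\mathsf x'-\mathsf x'')\cdot\zeta'+\Psi\,,\qquad\partial_{\mathsf x'}\Psi=\alpha(\mathsf x'-\mathsf x)+dF^\top\alpha(\mathsf x''-\mathsf F\mathsf x')\,.
$$
Integrating by parts in $\zeta,\zeta'$, we may cut off to $|\mathsf x-\mathsf x'|\leq R_*^{1/2}/R$ and $|\mathsf F\mathsf x'-\mathsf x''|\leq R_*^{1/2}/R'$. There $|\zeta-dF^\top\zeta'|\gtrsim R_*$ for large $R_*$. This holds by hypothesis if $R\asymp R'$, and trivially otherwise. Treat $e^{i\Psi}$ as part of the amplitude. Each integration by parts in $\mathsf x'$ gains $R_*^{-1/2}$. So the kernel is $O(R_*^{-\infty}\la\mathsf F\mathsf x-\mathsf x''\ra^{-\infty})$, where $F$ is extended to a bi-Lipschitz map. The same holds after applying powers of $\hat\zeta$ on either side. Schur's test and (a) conclude.

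(c) The kernels decay rapidly in $\mathsf x-\mathsf x'$. Freezing $x$ and linearizing $F$ cost $O(k^{-1/2})$. Conjugation preserves the magnetic phase up to $O(k|x-x'|^3)$.
\end{proof}

\subsection{Triangular decomposition}

We follow the method of Baladi and Tsujii \cite{BT}. Let $\zeta^s,\zeta^u$ be the restrictions of $\zeta$ to $E_s,E_u$. Choose $\lambda>1$ such that, for every branch, $dF^\top$ contracts $\zeta^s$ and expands $\zeta^u$ by a factor at least $\lambda^{10}$.

Let $\vartheta_2\in C_c^\infty(\Sigma)$ equal $1$ near $\supp\vartheta_1$. Choose a partition $\vartheta_2=\sum_{j\in\ZZ}p_j$, with $p_0$ compactly supported. For $j\neq0$, choose $\tilde p_j$ equal to $1$ on a uniform neighborhood of $\supp p_j$. We take all these symbols bounded in $S^0$, and for $j>0$ we require
$$
\supp\tilde p_j\subset\{\lambda^{j-2}\leq|\zeta^s|\leq\lambda^{j+2},\ |\zeta^u|\leq\lambda^2|\zeta^s|\}\,.
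$$
For $\tilde p_{-j}$ we exchange $s$ and $u$. Fix a large integer $\rho$ and a much larger even integer $\rho'$. For $j\neq0$ let $P_j=\Op(p_j)$ and $\tilde P_j=\Op(\tilde p_j)$, and let
$$
P_0=\la\hat\zeta\ra^{-\rho'},\qquad\tilde P_0=\Big(\vartheta_2-\sum_{j\neq0}\tilde P_jP_j\Big)\la\hat\zeta\ra^{\rho'}\,.
$$
Then $\sum\tilde P_jP_j=\vartheta_2$. By lemma \ref{lem:calculus}(b) with $F$ the identity, $\tilde P_0$ is bounded from $L^2$ to every $H^p_k$.

Let $\bL=(P_iL\tilde P_j)_{i,j}$ act on sequences $\bu=(u_j)$ with $\|\bu\|^2=\sum\lambda^{2\rho j}\|u_j\|_{L^2}^2$. Write $\bL=\bL_b+\bL_c$, where $\bL_b$ keeps the entries with $i<j$ and $i,j\neq0$. With the weights included, these entries are $O(\lambda^{\rho(i-j)})$, with a constant independent of $\rho$. For $\rho$ large, the norms in any row or column of $\bL_b$ add up to at most $\frac12$, and so $\|\bL_b\|\leq\frac12$. Lemma \ref{lem:calculus}(b) applies when $i\geq j$ and $i,j\neq0$, and (a) applies when $ij=0$. They give, with the weights included,
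\begin{equation}\label{eqn:entries}
\|(\bL_c)_{ij}\|+k^{-d}\|(\bL_c)_{ij}\|_1\leq C\lambda^{-|i|-|j|}\,.
\end{equation}

\begin{proposition}\label{prop:upper}
The function $d_B$ is entire, and $\log|d_B(z+ik)|\leq Ck^d$ locally uniformly in $z$.
\end{proposition}

\begin{proof}
We have $\bL^p=(P_iL^p\tilde P_j)$, and $\bL_b^p$ has zero diagonal. So
$$
\tr(\bL^p-\bL_b^p)=\lim_{l\to\infty}\tr\Big(L^p\sum_{|j|\leq l}\tilde P_jP_j\Big)=\tr^\flat L^p\,,
$$
because for fixed $k$ the partial sums are a mollifier, up to a smoothing operator tending to $0$. By (\ref{eqn:flat}),
\begin{equation}\label{eqn:det}
d_B(s)=\det\big(1-(1-\bL_b)^{-1}\bL_c\big)\,.
\end{equation}
This holds first for large $\Re z$, and continues $d_B$ to any bounded region. The bound follows from (\ref{eqn:entries}).
\end{proof}

\subsection{The gap}

\begin{proposition}\label{prop:gap}
Let $B$ be critical or subcritical, and let $z$ be in its gap. For large $k$ we have $\|(1-\bL)^{-1}\|\leq C$, and hence $d_B(z+ik)\neq0$.
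\end{proposition}

\begin{proof}
The operator $1-\bL$ is Fredholm of index $0$. If the claim fails, there are unit vectors $\bu$ with $(1-\bL)\bu\to0$ along a sequence $k\to\infty$. Let $u=\sum\tilde P_ju_j$. It is bounded in $H_k^{-\rho-1}$, and $u-Lu\to0$ there. By lemma \ref{lem:calculus},
\begin{equation}\label{eqn:cone}
\|\Op(a)u\|_{L^2}\leq C_a\quad\text{if }a\in S^{\rho-1},\ \supp a\subset\{|\zeta^u|\leq\lambda^{-4}|\zeta^s|\}\,.
\end{equation}
No subsequence of $u$ tends to $0$ in $H_k^{-\rho-2}$. Otherwise every component of $\bL\bu$, hence of $\bu$, would tend to $0$. Then $\bL_c\bu\to0$, which contradicts $\|\bL_b\|\leq\frac12$.

Let $\tilde u=\tilde Lu$, so that $\vartheta_1\tilde u-u\to0$. Along a subsequence, $\la\Op(a)\tilde u,\tilde u\ra$ converges for all Schwartz symbols with values in the compact operators. By lemma \ref{lem:calculus}(c) the limit is a positive functional. So it is a two-microlocal measure (see \cite{FK}), that is, it has the form
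$$
\int\tr\big(a(x,\cdot)^{\rm Weyl}\varrho(x)\big)\,d\nu(x),\qquad\varrho(x)\geq0\,.
$$
It is not zero, by the previous paragraph and the compactness of the amplitudes of $\tilde L$.

At each $x$ we use the Schr\"odinger representation in which $p=\zeta^u$ is the position variable. Then $\varrho(x)$ defines a seminorm $|f|_x$ on the Schwartz functions $f:E_u^*(x)\to\cF$. It has two properties.

First, let $\sigma=\Re z$. By (\ref{eqn:renewal}) and lemma \ref{lem:calculus}(c), every branch carries the measure $|f|_x^2\,d\nu$ to $|f'|^2_{Fx}\,d\nu$, where
\begin{equation}\label{eqn:push}
f'(p)=e^{-\sigma t+J_t/2}B(x,t)\,f(dF^\top p)\,.
\end{equation}
Second, the region $|p|\leq2$ lies in the cone of (\ref{eqn:cone}) outside a compact set. So for $\rho$ large and $f$ supported in the unit ball,
\begin{equation}\label{eqn:regular}
|f|_x\leq C(x)\,\|f\|_{H^{-d-2}},\qquad\int_{\Sigma_0}C(x)^2\,d\nu<\infty\,,
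\end{equation}
where $H^{-d-2}$ is the usual Sobolev space in $p$.

Take a bounded Borel field of test functions $f\in C_c^\infty$ over $\Sigma_0$. For large $t$, push it to $\Sigma_0$ by returns with times in $[t,t+t_0]$. The multiplicity of this map is bounded independently of $t$. In $H^{-d-2}$ we have
$$
e^{J_t}f(dF^\top p)=\Big(\int f\Big)\delta_0+O(e^{-\chi t})\,.
$$
If $\int f=0$, then (\ref{eqn:push}) and (\ref{eqn:regular}) bound $\int|f|_x^2\,d\nu$ by $Ce^{2(-\sigma+\chi/16-\chi)t}$, which tends to $0$. So the seminorm depends only on $\xi=\int f\in\cF$. It is bounded by a multiple of $C(x)|\xi|$, and it is invariant under
$$
\xi\mapsto e^{-\sigma t-J_t/2}B(x,t)\xi\,.
$$

In the subcritical case this map tends to $0$, so the seminorm vanishes. In the critical case, fields in $\cL$ shrink to $0$ in forward time if $\sigma>\max\phi$, and in backward time if $\sigma<\min\phi$. So they are null. Any other field approaches $\cL$ in forward time, because $\sigma>-\chi/4$. Hence $\varrho\,\nu=0$ on $\Sigma_0$, and by invariance on $\Sigma$. This is a contradiction.
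\end{proof}

Since $\bL$ depends continuously on $z$ and $B$, uniformly in $k$, the bound is uniform on compact families.

\subsection{Mean values}

\begin{lemma}\label{lem:ergodic}
Let $f\in C^\infty(SM,\RR)$ satisfy $\int f\,d\mu=0$, and put $B_\epsilon=Be^{\epsilon\int_0^tf\circ\varphi_u\,du}$. Then
$$
\partial_\epsilon\log d_{B_\epsilon}(z+ik)=o(k^d)\,,
$$
locally uniformly as long as $B_\epsilon$ is critical and $z$ is in its gap.
\end{lemma}

\begin{proof}
The derivative depends only on the integrals of $f$ over closed orbits. So at any given $\epsilon$ we may differentiate in the direction of $f_R=\frac1R\int_0^Rf\circ\varphi_u\,du$ instead. Take for $R$ a small multiple of $\log k$. The derivative $\bL'$ is obtained by multiplying each amplitude by $\beta(x)=\int_0^{\tau(x)}f_R(\varphi_ux)\,du$, where $\tau$ is the return time. This is an allowed amplitude, so $\bL'$ obeys the same estimates as $\bL$. By ergodicity, $\|\beta\|_{L^2}\to0$. Hence for fixed $i,j$,
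$$
\|P_i\beta\,\cU\tilde P_j\|_1\leq\|P_i\beta\|_2\,\|\cU\tilde P_j\|_2=o(k^d)\,.
$$
By (\ref{eqn:det}), the derivative equals
$$
-\tr\Big((1-\bL)^{-1}\big(\bL_c'+\bL_b'(1-\bL_b)^{-1}\bL_c\big)\Big)\,.
$$
Expand the inner bracket into products of entries. After division by $k^d$, the series converges absolutely in trace norm, uniformly in $k$, and each term tends to $0$. Proposition \ref{prop:gap} concludes.
\end{proof}

For a function $f(s)$ we write
$$
\la f\ra_T(z)=\frac1T\int_T^{2T}k^{-d}f(z+ik)\,dk\,.
$$

\begin{proposition}\label{prop:mean}
Fix $-\chi/16<\sigma<0$, and let $B^h$ be a holomorphic family of cocycles defined near $h=0$.

\emph{(a)} If they are subcritical, then $\la\log|d_{B^h}|\ra_T(\sigma)\to0$ uniformly for small $h$.

\emph{(b)} Suppose that they are critical, with exponents $\phi_h=O(|h|)$. Then every sequence $T\to\infty$ has a subsequence along which, for some $\kappa\geq0$,
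$$
\la\log|d_{B^h}|\ra_T(\sigma)\to\kappa\Big(\int\phi_h\,d\mu-\sigma\Big)
$$
uniformly for small $h$. If $d_{B^0}$ has $\gtrsim T^{d+1}$ zeros in $\{|\Re s|<1,\ T+1<\Im s<2T-1\}$, then $\kappa>0$.
\end{proposition}

\begin{proof}
For any cocycle, the subharmonic functions $k^{-d}\log|d_B(z+ik)|$ are locally bounded above, and tend to $0$ for large $\Re z$. So they and their averages are relatively compact in $L^1_{loc}$ \cite[Theorem 4.1.9]{H}. A limit of $\la\log|d_B|\ra_T$ does not depend on $\Im z$, hence it is a convex function of $\Re z$. It is affine on each component of the gap, and zero on the component to the right. In the gap, the averages for $B^h$ are pluriharmonic in $(z,h)$ and bounded above. By Harnack's inequality, the convergence there is locally uniform in $(z,h)$. This proves (a).

For (b), restrict $h$ so that $|\phi_h|<|\sigma|/4$. On $|\Re z-\sigma|<|\sigma|/2$, a subsequence converges to a pluriharmonic function independent of $\Im z$. Such a function has the form $u(h)-\kappa\Re z$, with $\kappa$ constant.

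Fix $h$ and a small $\eta>0$, and let $\bar\phi=\int\phi_h\,d\mu$. Choose a smooth $f$ of mean zero with $|\phi_h+f-\bar\phi|\leq\eta$. By lemma \ref{lem:ergodic}, twisting $B^h$ by $\epsilon f$, $0\leq\epsilon\leq1$, does not change the limit near $\Re z=\sigma$. For $\epsilon=1$, a further subsequence therefore gives a convex function equal to $u(h)-\kappa\Re z$ for $\sigma<\Re z<\bar\phi-\eta$, and to $0$ for $\Re z>\bar\phi+\eta$. Convexity forces $\kappa\geq0$ and $|u(h)-\kappa\bar\phi|\leq\kappa\eta$. Now let $\eta\to0$.

For $h=0$ the limit is $\kappa\max(-\Re z,0)$ on $\Re z>-\chi/4$. Its Laplacian is $2\pi$ times the limit of the averaged counting measures of the zeros. So $\kappa>0$ if the zeros in the hypothesis lie in $|\Re s|<\chi/8$. We normalize the metric so that $\chi>8$, which loses no generality and makes this automatic.
\end{proof}

\section{The mean value of the wave invariants}\label{sec:mean}

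The weights $T_{\gamma,j}$ involve the horospheres, which depend only continuously on $v$. To obtain smooth cocycles we let the hypersurface vary. This extends to higher jets the Grassmann extension of \cite{CV} and \cite{FT1}.

Multiplying $A$ by a function of $y$ conjugates $D$ and all the $H_j$. So $AH_jA^{-1}$ does not depend on the chosen solution of $Xw=-m/2$, and it makes sense for any hypersurface. Taking $A=1$ on the hypersurface, we see that the Taylor coefficients of this operator are polynomials in the jet $z$, smooth in $v$.

Fix a large integer $K$, and use jets $z$ of an order that is large with respect to $K$. Let $\Phi_t^h(v,z)$ be the flow, on polynomials of degree $\leq K$, of the truncation of
\begin{equation}\label{eqn:oneway}
\dot f=\Big(-Y\cdot\partial_y-\frac m2+\sum_{j=1}^3h^jAH_jA^{-1}\Big)f\,.
\end{equation}
From now on $h$ is a small complex parameter, independent of $s$. Let $\Phi^h_\gamma$ be the value of this flow around $\gamma$, at $z=e(v)$.

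\begin{lemma}\label{lem:truncation}
For $j\leq3$, the coefficient of $h^j$ in $\tr\Phi_\gamma^h$ is $T_{\gamma,j}+O(e^{-(K-7)\chi\ell_\gamma})$.
\end{lemma}

\begin{proof}
Without truncation, the monodromy of (\ref{eqn:oneway}) is conjugate to $e^{s\ell}\Pi$ modulo $h^4$. Its coefficients are integrals, over simplices of volume $O(\ell^3)$, of products of transports and differential operators of total order $\leq6$. Each product is a sum of terms $f\mapsto c_\alpha\cdot(\partial^\alpha f)\circ g$, with $|\alpha|\leq6$. By lemma \ref{lem:jets}, the jets of $c_\alpha$ are bounded and those of $g$ are $O(e^{-\chi\ell})$.

Replace $g$ by $\epsilon g$. The flat trace of such a term is a polynomial in finitely many Taylor coefficients and in the entries of $(1-\epsilon g'(0))^{-1}$. So it is holomorphic and bounded for $|\epsilon|\leq C^{-1}e^{\chi\ell}$. Its coefficient of $\epsilon^i$ is the trace of the diagonal block of degree $i+|\alpha|$. This is the holomorphic fixed point formula \cite{R} for $f\mapsto c_\alpha\cdot f(\epsilon g+a)$, differentiated at $a=0$, with $c_\alpha$ and $g$ replaced by Taylor polynomials. By Cauchy's estimate, the degrees above $K$ contribute $O(e^{-(K-5)\chi\ell})$.

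The remaining difference comes from finitely many closed chains of blocks that visit a degree above $K$. All degrees in such a chain are $\geq K-5$, so lemma \ref{lem:jets} gives the same bound.
\end{proof}

For $h=0$, the flow $\Phi_t^0(v,e(v))$ multiplies the jet of $A$, normalized to be $1$ at the origin, by $e^{-J_t/2}$. On jets vanishing at the origin it is $O(e^{-J_t/2-\chi t})$. This dominated splitting persists for small $h$, holomorphically in $h$. So there are continuous $f_h(v)$, equal to $1$ at the origin, and $\Omega_h=O(h)$, such that
$$
\Phi_t^h(v,e(v))f_h(v)=e^{-J_t/2+\int_0^t\Omega_h(\varphi_uv)du}f_h(\varphi_tv)\,.
$$

\begin{lemma}\label{lem:Omega}
We have $\Omega_h=hX\psi_1+h^2X\psi_2+h^3X\psi_3+O(h^4)$.
\end{lemma}

\begin{proof}
Let $\psi=h\psi_1+h^2\psi_2+h^3\psi_3$. By (\ref{eqn:wkb}) and (\ref{eqn:factor}), $Ae^\psi$ solves the untruncated equation (\ref{eqn:oneway}) modulo $h^4$. Normalize it at the origin. For $j\geq1$, the coefficient of $h^j$ of a normalized solution is the unique bounded solution of an inhomogeneous transport equation. Its part of degree $\leq K-2j$ involves the coefficient of $h^{j-i}$ only in degrees $\leq K-2j+2i$. By induction, truncation does not affect this part. For $K\geq6$ the multipliers therefore agree modulo $h^4$.
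\end{proof}

\begin{theorem}\label{thm:mean}
The series $D_1,D_2,D_3$ extend meromorphically to $\Re s>-\chi$. Let $-\chi/16<\sigma<0$. Every sequence $T\to\infty$ has a subsequence along which, for some $\kappa>0$,
$$
\la\log|Z|\ra_T(\sigma)\to\kappa|\sigma|,\qquad\la D_j\ra_T(\sigma)\to-\kappa\Lambda_j\quad(j=1,2,3)\,.
$$
\end{theorem}

\begin{proof}
Norm the complexified jets $z$ with rapidly decreasing weights on the successive degrees. The diagonal blocks of the linearized eikonal equation are $\leq-2\chi$. So, on a small ball around $e(v)$, the flow $z\mapsto z_t$ is holomorphic with Lipschitz constant $e^{-\chi t}$. Over $\Sigma$, take balls $\mathcal B_x$ of half that radius, centered at a close smooth approximation of $e$. Every return maps $\mathcal B_x$ uniformly inside $\mathcal B_{\varphi_tx}$.

Let $\cP_t$ be the linearized flow on the contact planes, and let $o_t$ be parallel transport on the orientation line of $v^\perp$. Put
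$$
C^{a,b}_t(x,z)=\wedge^a\frac{\partial z_t}{\partial z}\otimes\wedge^b\cP_t\otimes o_t\otimes\Phi_t^h(x,z)\,.
$$
On Bergman spaces of vector valued holomorphic functions on the balls, consider
$$
f\mapsto C_t^{a,b}(x,z)^\top f(z_t)\,,
$$
and let $B^{a,b}(x,t)$ be its transpose. After trivializing over $\Sigma$, this is a cocycle, holomorphic in $h$. By the fixed point formula \cite{R}, $\tr B_\gamma^{a,b}$ is $\tr C^{a,b}_\gamma/\det(1-\partial z_\ell/\partial z)$, evaluated at $z=e(v)$. Since $\det(1-\cP_\gamma)$ has sign $(-1)^do_\gamma$, we get
$$
Z(s,h):=\prod_{a,b}d_{B^{a,b}}(s)^{(-1)^{a+b+d}}=\exp\Big(-\sum_\gamma\frac{\tr\Phi^h_\gamma}{n_\gamma}\,e^{-s\ell_\gamma}\Big)\,.
$$
The number of closed geodesics grows at most exponentially. So for $K$ large, lemma \ref{lem:truncation} shows that the coefficient of $h^j$ in $\log Z(s,h)$, $j\leq3$, is $-D_j(s)$ plus a bounded holomorphic function on $\Re s>-\chi$. This gives the meromorphic extension.

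As $z_t$ approaches $e(\varphi_tv)$ exponentially, Gronwall's lemma gives $\|\Phi^h_t\|\leq Ce^{-J_t/2+C|h|t}$ on the balls. The norm of $\wedge^b\cP_t$ is $O(e^{J_t})$ for $b=d$, and $O(e^{J_t-\chi t})$ otherwise. So, for small $h$, $B^{a,b}$ is subcritical unless $(a,b)=(0,d)$.

The cocycle $B^{0,d}$ preserves the finite dimensional space of evaluations at $e(v)$. Inside it, it preserves the line $\cL=\wedge^dE_u\otimes o\otimes f_h$. On the two successive quotients, $e^{-J_t/2}B^{0,d}$ is $O(e^{(C|h|-\chi)t})$. Splitting the time into two halves, we see that $B^{0,d}$ is critical with exponent $\Re\Omega_h$.

By \cite[Theorem 1.1]{FT1}, for every small $\epsilon>0$ the function $Z$ has $\gtrsim T^{d+1}$ zeros with $|\Re s|<\epsilon$ and $T+1<\Im s<2T-1$. By proposition \ref{prop:gap}, for large $T$ they are zeros of $d_{B^{0,d}}$ at $h=0$. Proposition \ref{prop:mean} now gives
$$
\la\log|Z(\cdot,h)|\ra_T(\sigma)\to\kappa\Big(\Re\int\Omega_h\,d\mu-\sigma\Big),\qquad\kappa>0\,.
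$$
These are harmonic functions of $h$, so their Taylor coefficients converge. Lemma \ref{lem:Omega} identifies the limits.
\end{proof}

\begin{corollary}\label{cor:audible}
Among closed negatively curved manifolds, the Laplace spectrum determines $\int|\nabla w|^2d\mu$ and, for each $c$, $\int|\nabla\psi_1|^2d\mu$. For an oriented surface it determines the Godbillon--Vey number of the weak unstable foliation.
\end{corollary}

\begin{proof}
Apply corollary \ref{cor:Dj}, theorem \ref{thm:mean} and lemma \ref{lem:Lambda} to two isospectral manifolds, along a common subsequence.

On a surface, let $m'$ be the derivative of $m$ along the unit circles. It is the $\mu$-divergence of the unit horocyclic field, so it is twice the horocyclic derivative of $w$. Hence $4|\nabla w|^2=m^2+m'^2$. By the Riccati equation, $\int m^2d\mu$ is minus the mean Gauss curvature, which is a spectral invariant. So $\int m'^2$ is one too. By Mitsumatsu's formula (see \cite{HK}), the Godbillon--Vey number is $4\pi^2(2-2g)-3\int_{SM}m'^2\,d\vol$.
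\end{proof}

\begin{corollary}\label{cor:undistorted}
If the trace formula is exact with shift $c$, then $q=0$ and $c=\int|\nabla w|^2d\mu$.
\end{corollary}

\begin{proof}
We have $D_1=D_3=0$, so $\Lambda_1=\Lambda_3=0$. Hence $\nabla\psi_1=0$ and $q=X\psi_1=0$.
\end{proof}

Thus $A\,f(b-t)$ solves the shifted wave equation for every profile $f$.

\section{Converse to the Selberg trace formula}\label{sec:converse}

We first pass from horospheres to spheres. Write the formal series (\ref{eqn:hadamard}) as
$$
G_s(x,y)\sim C_ns^{(n-3)/2}e^{-sr}\,\Theta^{-1/2}\exp\Big(\sum_{j\geq1}h^j\beta_j(x,y)\Big),\qquad h=\frac1{2s}\,.
$$
The $\beta_j$ are symmetric. As a function of $y$, the exponent solves (\ref{eqn:wkb}) with $b$ replaced by $r$, $A$ by $\Theta^{-1/2}$, and $q$ by $q_x=\Theta^{1/2}(\Delta+c)\Theta^{-1/2}$.

\begin{lemma}\label{lem:spheres}
Suppose that $q=0$. As $r\to\infty$, the function $q_x$ and all derivatives of positive order of the $\beta_j$ decay exponentially, and each $\beta_j$ tends uniformly to a constant. Moreover, $c$ is the bottom of the spectrum of $-\Delta$ on $\tM$.
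\end{lemma}

\begin{proof}
The difference $\delta U$ between the second fundamental forms of a sphere and of the tangent horosphere satisfies $\delta\dot U=-U_x\,\delta U-\delta U\,U$, where $U_x,U\geq\chi$. So it decays exponentially. By lemma \ref{lem:jets} and induction on the degree, the same holds for the differences of the higher jets, and for the jets of $d\log\Theta^{-1/2}-dw$. Hence $q_x$ decays exponentially, with all its $y$-derivatives.

The transport equations (\ref{eqn:wkb}) and lemma \ref{lem:jets} then give the decay of the $y$-derivatives of $\beta_j$, by induction on $j$. The $x$-derivatives decay by symmetry, and the mixed ones by elliptic estimates on $\tM\times\tM$. So $\lim_r\beta_j(x,\exp rv)$ exists uniformly. It is continuous on $SM$ and flow invariant, hence constant.

The positive solution $A$ shows that the spectrum of $\tM$ lies in $[c,\infty[$. Since $q_x\to0$, the functions $\Theta^{-1/2}f(r/R)$, with $f\in C_c^\infty(]1,2[)$ and $R\to\infty$, form a Weyl sequence for $c$.
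\end{proof}

\begin{proposition}\label{prop:scalar}
If $q=0$ and $n\geq3$, then the scalar curvature is constant.
\end{proposition}

\begin{proof}
Let a bar denote the mean over $v\in S_xM$, at $y=\exp rv$. We have $\partial_r\beta_2=\Theta\operatorname{div}(\Theta^{-1}\nabla\beta_1)$ and $\Theta^{-1}d\vol=dr\,dv$. Hence $\bar\beta_2'=\bar\beta_1''$, so $\bar\beta_2-\bar\beta_1'$ does not depend on $r$. Letting $r\to\infty$, lemma \ref{lem:spheres} shows that it does not depend on $x$ either.

Now let $r\to0$. The $j$-th integral in (\ref{eqn:hadamard}) is a constant times $(rh)^\nu K_\nu(sr)$, with $\nu=j+1-n/2$. The expansion
$$
K_\nu(u)\sim\sqrt{\frac\pi{2u}}\,e^{-u}\Big(1+\frac{4\nu^2-1}{8u}+\ldots\Big)
$$
gives, for constants $c_1,c_2$ depending only on $n$,
$$
\beta_1=\frac{c_1}r+ra_1,\qquad\beta_2=\frac{c_2}{r^2}+(3-n)a_1+O(r^2)\,.
$$
Therefore $\bar\beta_2-\bar\beta_1'=(2-n)\big(S(x)/6+c\big)$.
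\end{proof}

\begin{proposition}\label{prop:two}
If $q=0$ and $n=2$, then the curvature is constant.
\end{proposition}

\begin{proof}
Write the metric as $e^{2u}g_0$, with $g_0$ hyperbolic, and let $\bar K$ be its mean Gauss curvature. The Dirichlet integral is conformally invariant, and large $g_0$-circles equidistribute in $M$. So the radial Weyl sequence of $g_0$ for $\frac14$ gives
$$
c\leq\frac{\vol(M,g_0)}{4\vol(M)}=-\frac{\bar K}4=\frac14\int m^2\,d\mu=\int(Xw)^2\,d\mu\,.
$$
But $c=\int|\nabla w|^2d\mu$. So $w$, and hence $m$, is constant on each horocycle. Horocycles are dense in $SM$, so $m$ is constant. The Gauss curvature is $-m^2-Xm$.
\end{proof}

\begin{proposition}\label{prop:three}
If $q=0$ and $n=3$, then the sectional curvature is constant.
\end{proposition}

\begin{proof}
In dimension three the formal series is
$$
G_s=\theta^{-1/2}\sum_ja_j\Big(-\frac{\partial}{\partial(s^2)}\Big)^j\frac{e^{-sr}}{4\pi r}\,.
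$$
So $\mathcal K=G_{-s}-G_s$ has smooth terms. Apply Green's formula to high truncations, with $s$ imaginary. To any order in $1/s$, and with derivatives in $x,x'$,
$$
\mathcal K(x,x')=\int\big(G_s(x,\cdot)\,\partial_{\bf n}G_{-s}(x',\cdot)-G_{-s}(x',\cdot)\,\partial_{\bf n}G_s(x,\cdot)\big)\,,
$$
where we integrate over a sphere of radius $R$ enclosing $x$ and $x'$.

Differentiate once in $x$ and once in $x'$, put both at the center, and divide by $\mathcal K(x,x)$. The oscillating factors cancel. Derivatives falling on $e^{\mp sr}\Theta^{-1/2}$ produce a polynomial in $s$, with coefficients bounded in $R$. By lemma \ref{lem:spheres}, as $R\to\infty$ the derivatives of the $\beta_j$ disappear, and their limits cancel in the quotient. Thus $\nabla_x\nabla_{x'}\mathcal K/\mathcal K$ has no negative power of $s$ on the diagonal.

On the other hand, the explicit formula shows that the traceless part of its coefficient of $s^{-2}$ is that of $-\frac12\nabla_x\nabla_{x'}a_1$. As $a_1$ is symmetric, and constant on the diagonal by proposition \ref{prop:scalar}, we have $\nabla_x\nabla_{x'}a_1=-\nabla_x^2a_1$ there. For constant $S$, the classical coincidence limit \cite{C} is
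$$
180\,\nabla_i\nabla_ja_1=3\Delta R_{ij}-4R_{ik}R_{jk}+2R_{ikjl}R_{kl}+2R_{iklp}R_{jklp}\,.
$$
So this tensor is a multiple of the metric. Let $E$ be the traceless Ricci tensor. In dimension three the curvature tensor is a function of $\Ric$, and the condition becomes
$$
\Delta E=4\Big(E^2-\frac13|E|^2\,{\rm Id}\Big)+\frac S3E\,.
$$
Since $\operatorname{div}E=0$, commuting derivatives gives
$$
\int\nabla_iE_{jk}\nabla_jE_{ik}=-\int\Big(3\tr E^3+\frac S2|E|^2\Big)\,.
$$
Combining the last two equations,
$$
\frac12\int|\nabla_iE_{jk}-\nabla_jE_{ik}|^2=\int\Big(\frac S6|E|^2-\tr E^3\Big)=\int\sum_i\Big(\frac S6-E_i\Big)E_i^2\,,
$$
where the $E_i$ are the eigenvalues of $E$. Now $S/6-E_i$ is the sectional curvature of the plane orthogonal to the $i$-th eigenvector, so it is negative. Hence $E=0$.
\end{proof}

In higher dimensions we use the following theorem of Wang and Zhu (see \cite{WZ1}, \cite{WZ2}). The equality case was obtained independently by Bei and Cecchini \cite{BC}.

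\emph{Let $M$ be a closed rationally essential $n$-manifold whose universal cover is spin and whose fundamental group satisfies the strong Novikov conjecture. If $S\geq-n(n-1)$, then the bottom of the spectrum of $\tM$ is at most $(n-1)^2/4$, and equality implies that $M$ is hyperbolic.}

The hypotheses hold in negative curvature, after passing to the orientation cover.

\begin{theorem}\label{thm:main}\textbf{(Converse to the Selberg trace formula)}
Let $M$ be a closed negatively curved $n$-manifold with an exact trace formula with shift $c$. Then the scalar curvature $S$ is constant, $c$ is the bottom of the spectrum of $\tM$, and
$$
c\leq-\frac{n-1}{4n}\,S\,.
$$
Equality holds if and only if the sectional curvature is constant. If $n\leq3$, the sectional curvature is constant.
\end{theorem}

\begin{proof}
By corollary \ref{cor:undistorted} we have $q=0$. Lemma \ref{lem:spheres} identifies $c$. For $n\leq3$, use propositions \ref{prop:two} and \ref{prop:three}. For $n\geq4$, use proposition \ref{prop:scalar} and the theorem of Wang and Zhu. In constant curvature $-1$ the bottom of the spectrum is $(n-1)^2/4$, so equality holds.
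\end{proof}

\begin{corollary}
The spectrum of a closed negatively curved manifold of dimension $2$ or $3$ is the non-trivial divisor of a Dirichlet series if and only if the curvature is constant.
\end{corollary}

\begin{proof}
In constant curvature, take the shifted Selberg zeta function \cite{Ga}. Conversely, such a Dirichlet series gives an exact trace formula, as we saw in section \ref{sec:invariants}.
\end{proof}

\begin{corollary}
Let $M$ be closed and negatively curved, and let $c=(n-1)^2/4$. Suppose that, on $\RR$, $\sum_j\cos(\tau_jt)$ equals the identity term of Selberg's formula for a hyperbolic $n$-manifold of the same volume, plus a locally finite combination of Dirac masses away from $0$. Then $M$ has constant curvature $-1$. In particular this holds if $M$ is isospectral to a hyperbolic manifold.
\end{corollary}

\begin{proof}
The germ at $t=0$ determines the heat invariants. So the mean scalar curvature is $-n(n-1)$, and we are in the equality case of theorem \ref{thm:main}.
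\end{proof}

A closed negatively curved locally symmetric space $M_0$ of entropy $h_0$ has an exact trace formula with shift $c_0=h_0^2/4$ (see \cite{Ga}).

\begin{theorem}\label{thm:rank-one}
Let $n\geq3$, and let $M$ be closed, negatively curved and homotopy equivalent to $M_0$. If $M$ has an exact trace formula with shift $c$, then
$$
c^{n/2}\vol(M)\geq c_0^{n/2}\vol(M_0)\,,
$$
with equality if and only if $M$ is homothetic to $M_0$.
\end{theorem}

\begin{proof}
Let $\sigma_x$ be the visual probability measure on $\partial\tM$. As in lemma \ref{lem:Lambda}, $d\sigma_x/d\sigma_{x'}=A(x)^2/A(x')^2$. Applying $\Delta$ to the total mass gives $\int(\Delta w+2|\nabla w|^2)\,d\sigma_x=0$. Since $q=0$, we get $\int|\nabla w|^2d\sigma_x=c$ at \emph{every} point $x$.

We now use the method of Besson, Courtois and Gallot \cite{BCG}, with $\sigma_x$ in place of the Patterson--Sullivan measure. Let $F(x)$ be the barycenter in $\tM_0$ of the image of $\sigma_x$ under the boundary map. Let $b_0$ denote the Busemann functions of $\tM_0$, and put $\mathsf H=\int db_0^2\,d\sigma_x$ and $\mathsf K=\int\nabla^2b_0\,d\sigma_x$ at $F(x)$. Differentiating the equation of the barycenter gives
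$$
|\mathsf K(dF\xi,\eta)|\leq2\,\mathsf H(\eta,\eta)^{1/2}\Big(\int dw(\xi)^2\,d\sigma_x\Big)^{1/2}.
$$
By \cite{BCG}, and \cite{Ru} in the octonionic case, $\sqrt{\det\mathsf H}/\det\mathsf K\leq(\sqrt n/h_0)^n$. Equality holds only if $\mathsf H$ and $\mathsf K$ are multiples of the metric. Hence $|\operatorname{Jac}F|\leq(c/c_0)^{n/2}$, with equality only where $dF$ is a homothety. Finally, $F$ descends to a homotopy equivalence $M\to M_0$, and we integrate over $M$.
\end{proof}

\begin{remark}
Only $D_1=D_3=0$ was used. So on a negatively curved surface or $3$-manifold of non-constant curvature, one of the first three corrections to the Gutzwiller formula survives the summation over geodesics of equal length, for every choice of $c$.
\end{remark}

\begin{remark}
We expect that every closed negatively curved manifold with an exact trace formula is locally symmetric. For $n\geq4$ we have not proved this. By corollary \ref{cor:undistorted}, it would follow from showing that $\Delta A+cA=0$ on every leaf forces local symmetry.
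\end{remark}

\begin{thebibliography}{DDMO}

\bibitem[BT]{BT} V. Baladi, M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. 469 (2008), 29--68.

\bibitem[BC]{BC} F. Bei, S. Cecchini, \emph{Geometric rigidity via almost-harmonic twisted spinors}, arXiv:2606.19567.

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[C]{C} S. M. Christensen, \emph{Vacuum expectation value of the stress tensor in an arbitrary curved background: the covariant point-separation method}, Phys. Rev. D 14 (1976), 2490--2501.

\bibitem[CV]{CV} P. Cvitanovi\'c, G. Vattay, \emph{Entire Fredholm determinants for evaluation of semiclassical and thermodynamical spectra}, Phys. Rev. Lett. 71 (1993), 4138--4141.

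\bibitem[DDMO]{DDMO} J. DeWitt, S. Durham, J. Marshall Reber, T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[DG]{DG} J. J. Duistermaat, V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975), 39--79.

\bibitem[FT1]{FT1} F. Faure, M. Tsujii, \emph{The semiclassical zeta function for geodesic flows on negatively curved manifolds}, Invent. Math. 208 (2017), 851--998.

\bibitem[FT2]{FT2} F. Faure, M. Tsujii, \emph{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum}, Comm. Amer. Math. Soc. 4 (2024), 641--745.

\bibitem[FK]{FK} C. Fermanian Kammerer, \emph{Mesures semi-classiques 2-microlocales}, C. R. Acad. Sci. Paris 331 (2000), 515--518.

\bibitem[Ga]{Ga} R. Gangolli, \emph{Zeta functions of Selberg's type for compact space forms of symmetric spaces of rank one}, Illinois J. Math. 21 (1977), 1--41.

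\bibitem[Gu]{Gu} V. Guillemin, \emph{Wave-trace invariants}, Duke Math. J. 83 (1996), 287--352.

\bibitem[H]{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[Hu]{Hu} T. Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem[HK]{HK} S. Hurder, A. Katok, \emph{Differentiability, rigidity and Godbillon-Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990), 5--61.

\bibitem[MPM]{MPM} V. Mu\~noz, R. P\'erez Marco, \emph{Unified treatment of explicit and trace formulas via Poisson-Newton formula}, Comm. Math. Phys. 336 (2015), 1201--1230.

\bibitem[Ru]{Ru} Y. Ruan, \emph{The Cayley hyperbolic space and volume entropy rigidity}, Math. Z. 306 (2024).

\bibitem[R]{R} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976), 231--242.

\bibitem[S]{S} A. Selberg, \emph{Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian Math. Soc. 20 (1956), 47--87.

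\bibitem[Sh]{Sh} V. A. Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Siberian Math. J. 50 (2009), 929--944.

\bibitem[T]{T} S. Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. 25 (1973), 391--403.

\bibitem[VR]{VR} G. Vattay, P. E. Rosenqvist, \emph{Periodic orbit quantization beyond the semiclassical theory}, Phys. Rev. Lett. 76 (1996), 335--339.

\bibitem[WZ1]{WZ1} J. Wang, B. Zhu, \emph{Sharp bottom spectrum and scalar curvature rigidity}, preprint, 2024.

\bibitem[WZ2]{WZ2} J. Wang, B. Zhu, \emph{Scalar curvature, sharp bottom spectrum and geometric rigidity}, arXiv:2606.11957.

\bibitem[Z]{Z} S. Zelditch, \emph{Wave invariants for non-degenerate closed geodesics}, Geom. Funct. Anal. 8 (1998), 179--217.

\end{thebibliography}

\end{document}
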